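\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathfrak{R}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\dom}{\operatorname{dom}}

\title{Finite range of Bell correlation in low energy states of quantum field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that in every local quantum field theory in three or more space dimensions, the vacuum obeys the CHSH inequality exactly between two double cones whose distance exceeds a universal multiple of their radius. The same holds for every state whose energy spectrum lies below a universal multiple of the inverse radius. It also holds for every other bipartite Bell inequality, with constants that depend polynomially on the numbers of settings and outcomes. We assume only an irreducible, local, translation covariant net with positive energy and a vacuum vector. Thus no such theory, free or interacting, massive or massless, has a vacuum that is Bell correlated across arbitrary spacelike separated regions.
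\end{abstract}

\section{Introduction}

For a state $\rho$ and a pair of commuting von Neumann algebras, let $\beta(\rho)$ be the supremum of $\frac12|\rho(A_1(B_1+B_2)+A_2(B_1-B_2))|$ over self-adjoint contractions $A_i$ in the first algebra and $B_i$ in the second. The state is \emph{Bell correlated} if $\beta(\rho)>1$, that is, if it violates the CHSH inequality~\cite{chsh}. Summers and Werner showed that the vacuum of the standard field models attains the maximum $\sqrt2$ across tangent regions~\cite{sw87,sw88}. They also showed that, given a mass gap, $\beta-1$ has an upper bound that decays exponentially with the separation~\cite{sw95}. Halvorson and Clifton proved that across any two spacelike separated regions an open dense set of vectors is Bell correlated, and that every vector of bounded energy is entangled~\cite{hc}. It was found later that at all distances the vacuum is distillable~\cite{vw}, and that in the free scalar field it violates the CHSH inequality after local filtering~\cite{rrs}.

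None of this decides whether the vacuum itself, without filtering, stays Bell correlated at all distances. This question closes~\cite{hc}, is raised again in~\cite{ww}, and is Problem~12 of the list~\cite{oqp}, where it is posed for the massive free field. We answer it negatively for bounded regions, in all theories at once. We prove that there is an absolute constant $\Gamma$ with the following property. Take two double cones of radius $R$ with centers a distance $d$ apart, and a state with energy spectrum in $[0,\En]$. If
\begin{equation}\label{main}
R\,\max(\En,1/d)\le (kn)^{-\Gamma},
\end{equation}
then any $k$ measurements in each region, with $n$ outcomes each, have a local hidden variable model. The vacuum is the case $\En=0$. We need at least three space dimensions. We do not need a mass gap, a phase space condition, duality, Lorentz covariance or a Lagrangian.

Cluster estimates alone cannot give such a result. A violation can be carried by events of arbitrarily small probability, and the dense set in~\cite{hc} is built in just this way. We therefore have to control rare events on a logarithmic scale, uniformly over all local observables.

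In section~2 we isolate three inequalities on probabilities that together guarantee a local model. Section~3 contains some operator estimates, which we use in section~4 to bound local observables by the Hamiltonian. In section~5 we prove the two inequalities that concern rare events. In section~6 we deduce the main result, Proposition~\ref{theorem}, and show that an energy restriction is needed.

\section{Local models for weakly dependent measurements}

Let each of two parties have $k\ge2$ settings with $n\ge2$ outcomes. An \emph{event} is a setting together with one of its outcomes. A \emph{behavior} gives a joint probability $p(a,b)=p(b,a)$ to each pair of events of opposite parties, in such a way that the marginals $p(a),p(b)$ do not depend on the other party's setting. It is \emph{local} if it is a convex combination of deterministic behaviors. Equivalently, it satisfies all Bell inequalities with $k$ settings and $n$ outcomes.

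In the next proposition, (a) says that a rare event cannot make another comparably rare event likely, and (b) says that two events cannot nearly exclude each other. These are analogues of hypercontractivity~\cite{nelson} and of its reverse form~\cite{borell}. The proof is in the spirit of the local models for inefficient detectors~\cite{mp}.

\begin{prop}\label{classical}
Let $0<c\le1$ and $\nu,C\ge1$, and put $\delta=c/(8\nu)$. There is a number $\gamma$, depending only on $c,\nu,C$, such that a behavior is local whenever, for all events $a,b$ of opposite parties and in either order,
\begin{enumerate}
\item[(a)] $p(a,b)\le C\,p(a)^{1-\delta}p(b)^{c}$,
\item[(b)] $p(a,b)\ge C^{-1}\bigl(p(a)p(b)\bigr)^{\nu}$,
\item[(c)] $|p(a,b)-p(a)p(b)|\le(kn)^{-\gamma}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\sigma=1/(4\nu)$, $\theta=1/(6k^3n^2)$ and $q_0=(\theta/C)^{2/(c\sigma^2)}$, so that $q_0\le q_0^\sigma\le\theta$. Choose $\gamma$ so that $(kn)^{-\gamma}\le\theta q_0^2$ for all $k,n\ge2$. From (a) and (b) we get
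\begin{align}
p(a)\le q_0^\sigma,\ \ p(b)\le p(a)^\sigma&\quad\Longrightarrow\quad p(a,b)\le\theta\,p(a),\label{up}\\
q\le q_0,\ \ p(a),p(b)\ge q^\sigma&\quad\Longrightarrow\quad p(a,b)\ge q^{1/2}/C\ge q/\theta.\label{down}
\end{align}
Call an event \emph{rare} if its probability is less than $q_0$. List the rare events of both parties in order of increasing probability. We construct arrays $p_0=p,p_1,p_2,\dots$ with three properties:
\begin{itemize}
\item $p-p_j$ is a nonnegative combination of deterministic behaviors;
\item $p_j$ vanishes on pairs containing one of the first $j$ rare events;
\item $p_j\ge(1-jn\theta)p$ on all other pairs.
\end{itemize}
Note that $jn\theta\le\zeta\equiv2kn^2\theta=1/(3k^2)$, and that the marginals of $p_j$ are again independent of the other party's setting.

Suppose $p_j$ is given. Let $a$ be the next rare event, say of the first party, and put $q=p(a)$. If $q=0$ there is nothing to do. Otherwise call an event \emph{heavy} if its probability exceeds $q^\sigma$, and \emph{light} if not. No heavy event has been removed yet. By~\eqref{up}, $p(a,b)\le\theta q$ for light $b$. Hence the marginal $w=p_j(a)$ satisfies
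\[
q\ge w\ge(1-\zeta)(1-n\theta)q\ge kn\theta q .
\]
For each setting of the second party, partition $[0,w]$ into sets of measure $p_j(a,b)$, where $b$ runs over the events of that setting. The light events of all settings have total measure at most $kn\theta q\le w$, so we can arrange that their sets are pairwise disjoint.

Each point of $[0,w]$ now specifies outcomes for all settings of the second party, at most one of them light. We let the first party answer $a$ in the setting to which $a$ belongs. In each of its other settings it answers with an event $a'$ chosen as follows.

If there is no light outcome, $a'$ is a most probable event of the setting. It is heavy, since $1/n>q^\sigma$. If there is a light outcome $b$, then $a'$ maximizes $p(a',b)$. In this case $q\le p(b)\le q_0^\sigma$, because $b$ has not been removed, and $p(a',b)\ge p(b)/n>\theta p(b)$. So~\eqref{up}, with the parties exchanged, gives $p(a')>p(b)^\sigma\ge q^\sigma$, and again $a'$ is heavy.

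Obtain $p_{j+1}$ by subtracting the integral over $[0,w]$ of these deterministic behaviors. This clears all pairs containing $a$. Any other pair $(a',b)$ that is affected has $a'$ heavy. If $b$ is heavy, the pair loses at most $q\le\theta p(a',b)$, by~\eqref{down}. If $b$ is light, it loses at most
\[
p(a,b)\le\theta q\le\theta p(b)\le n\theta\,p(a',b).
\]
This completes the induction.

Let $p_*$ be the last array, $Z$ its total mass, and $\pi=p_*/Z$. Then $Z\ge(1-\zeta)(1-2nq_0)$. For events $a,b$ that are not rare, (c) gives $p(a,b)\ge(1-\theta)p(a)p(b)$, and therefore
\[
r(a,b)\equiv\frac{\pi(a,b)}{\pi(a)\pi(b)}\ge Z(1-\zeta)(1-\theta)\ge1-3\zeta=1-k^{-2}.
\]
To each choice of non-rare events $a_1,\dots,a_k,b_1,\dots,b_k$, one for every setting, assign the weight
\[
\prod_x\pi(a_x)\prod_y\pi(b_y)\Bigl[1+\sum_{x,y}\bigl(r(a_x,b_y)-1\bigr)\Bigr]\ge0 .
\]
Since $\sum_{a}\pi(a)(r(a,b)-1)=0$ within each setting, and likewise for $b$, the marginal of these weights on $(a_x,b_y)$ is $\pi(a_x,b_y)$. Thus $\pi$ is local, and so is $p$.
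\end{proof}

\section{Smoothed effects and their logarithms}

From now on $C$ denotes an absolute constant whose value may change, and numbered constants are absolute and fixed. An \emph{effect} is an operator between $0$ and $I$. Inner products are linear in the second entry, and $\omega_\psi=\langle\psi,\cdot\,\psi\rangle$.

Let $T$ be self-adjoint and put $A(t)=e^{itT}Ae^{-itT}$. We call a bounded operator $A$ \emph{smooth} if $t\mapsto A(t)$ is continuously differentiable in norm, and we write $\dot A$ for the derivative at $0$. A smooth $A$ preserves $\dom T$, and $TA=AT-i\dot A$ there. If $K$ is smooth, self-adjoint and invertible, taking real parts gives, for $\psi\in\dom T$,
\begin{equation}\label{ims}
\langle K\psi,TK\psi\rangle\le|\langle K\psi,KT\psi\rangle|+\Theta(K)\|K\psi\|^2,\qquad
\Theta(K)\equiv\tfrac12\|K^{-1}[K,\dot K]K^{-1}\|.
\end{equation}
If $K_1,\dot K_1$ commute with $K_2,\dot K_2$, then $\Theta(K_1K_2)\le\Theta(K_1)+\Theta(K_2)$.

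For $L\ge1$ and $\tau>0$ let
\[
g(t)=g_0e^{-4Lt^2/\tau^2},\qquad h=(g-g(\tau))_+,\qquad\eta=e^{-L},
\]
where $g_0$ is fixed by $\int h=1$. Then $1/(2\tau)\le g_0\le C\sqrt L/\tau$. The \emph{$(L,\tau)$-smoothing} of an effect $Q$ is the smooth effect
\[
G=\eta I+(1-\eta)Q_h,\qquad Q_h\equiv\int h(t)Q(t)\,dt .
\]
It satisfies $G\ge\eta I$ and $G\ge Q_h$. On $[-\tau,\tau]$ we have $|h'|\le(8L/\tau)(h+g(\tau))$, and $2\tau g(\tau)\le C\eta$. Hence, for some $C_1\ge1$,
\begin{equation}\label{lip}
-\kappa G\le\dot G\le\kappa G,\qquad\kappa=C_1L/\tau .
\end{equation}

\begin{lemma}\label{log}
Let $G$ be smooth, positive and invertible, with $-\kappa G\le\dot G\le\kappa G$. Put $A=\log G$ and $X_u=(G+u)^{-1}$ for $u>0$. Then:
\begin{enumerate}
\item[(i)] $\|[A,\dot A]\|\le6\kappa$;
\item[(ii)] $\Theta(G^{\lambda/2})\le\kappa\lambda^2/(1-\lambda)^2$ for $0<\lambda<1$;
\item[(iii)] $\int_0^\infty X_uGX_u\,du=I$, $\ \int_0^\infty\dot X_uG\dot X_u\,du\le\kappa^2I$, and $\|\dot X_u\|\le\kappa\|X_u\|$.
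\end{enumerate}
\end{lemma}

\begin{proof}
Write $\dot G=G^{1/2}SG^{1/2}$ with $\|S\|\le\kappa$. Substituting $u=e^v$ in $\dot A=\int_0^\infty X_u\dot GX_u\,du$ gives
\[
\dot A=\int\varphi(A-v)\,S\,\varphi(A-v)\,dv,\qquad\varphi(y)=\frac{e^{y/2}}{1+e^y}\le e^{-|y|/2}.
\]
By the Cauchy--Schwarz inequality, $\|\int f_1(A-v)Sf_2(A-v)\,dv\|\le\kappa\|f_1\|_2\|f_2\|_2$. For $|b|<1/2$, the operator $e^{bA}[A,\dot A]e^{-bA}$ is the difference of two such integrals, with
\[
(f_1,f_2)=(ye^{by}\varphi,\ e^{-by}\varphi)\quad\text{and}\quad(f_1,f_2)=(e^{by}\varphi,\ ye^{-by}\varphi).
\]
Since $\|e^{\pm by}\varphi\|_2^2\le2/(1-2|b|)$ and $\|ye^{\pm by}\varphi\|_2^2\le4/(1-2|b|)^3$, we get
\[
\|e^{bA}[A,\dot A]e^{-bA}\|\le6\kappa\,(1-2|b|)^{-2}.
\]
The case $b=0$ is (i). For $K=e^{\lambda A/2}$, Duhamel's formula gives
\[
K^{-1}[K,\dot K]K^{-1}=\dot KK^{-1}-K^{-1}\dot K=\int_0^{\lambda/2}\!\!\int_{-b'}^{b'}e^{bA}[A,\dot A]e^{-bA}\,db\,db',
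\]
and (ii) follows. The first claim in (iii) is functional calculus. The others follow from $\dot X_u=-X_uG^{1/2}SG^{1/2}X_u$ and $\|GX_u\|\le1$, which give $\dot X_uG\dot X_u\le\kappa^2X_uGX_u$ and $\|\dot X_u\|\le\kappa\|X_uGX_u\|\le\kappa\|X_u\|$.
\end{proof}

\section{Local observables and the energy}

By a \emph{vacuum net} we mean a family of von Neumann algebras $\R(O)$ on a Hilbert space $\Hi$, indexed by the double cones $O$ of Minkowski space $\mathbb R^{1+s}$, with $s\ge3$, such that the following hold.
\begin{enumerate}
\item \emph{Isotony and locality:} the algebras increase with the region, and algebras of spacelike separated regions commute.
\item \emph{Covariance and positive energy:} translations are implemented by a strongly continuous unitary representation $U$ whose generators $(H,\mathbf P)$ have joint spectrum in the closed forward cone.
\item \emph{Vacuum:} there is a $U$-invariant unit vector $\Omega$, and the union of the $\R(O)$ is irreducible.
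\end{enumerate}
We write $\omega=\omega_\Omega$ and $A(x)=U(x)AU(x)^*$. A scalar argument, a dot, or a smoothing refers to time translations unless we say otherwise. Let $\Hi_\En$ be the spectral subspace of $H$ for $[0,\En]$, and $\Pi_\En$ its projection. For local $A$,
\begin{equation}\label{weak}
A(\mathbf x)\to\omega(A)I\quad\text{weakly as }|\mathbf x|\to\infty,
\end{equation}
since every weak limit point commutes with all local algebras.

Fix points $\mathbf a_1,\mathbf a_2\in\mathbb R^s$ at distance $d$, and choose axes so that $\mathbf a_2-\mathbf a_1=de_1$. Let $\R_i(r)$ be the algebra of the double cone $\{|t|+|\mathbf x-\mathbf a_i|<r\}$, and let $\R_{12}(r)$ be generated by $\R_1(r)$ and $\R_2(r)$. Translation by $(t,\mathbf x)$ maps $\R_i(r)$ into $\R_i(r+|t|+|\mathbf x|)$. The algebras $\R_1(r)$ and $\R_2(r')$ commute if $r+r'\le d$.

The next lemma uses the fact that a local unitary cannot make the energy negative, as in the theory of passive states~\cite{pw}. Summing over commuting translates is an idea from Buchholz's harmonic analysis of local operators~\cite{buchholz}. This is where we need $s\ge3$.

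\begin{lemma}\label{grad}
Let $A=A^*$ be continuously differentiable in norm under translations in the span of $e_0,\dots,e_3$, and let $A$ and these derivatives lie in $\R_{12}(r)$. Suppose that $\|[A,\partial_eA]\|\le\chi$ for the six null vectors $e=e_0\pm e_j$, where $\chi>0$. Then for every unit vector $\psi\in\dom H$,
\[
|\omega_\psi(A)-\omega(A)|^2\le Cr^2\chi\,\omega_\psi(H).
\]
\end{lemma}

\begin{proof}
If $d<2r$ put $\ell=4r$. Otherwise choose $\ell\in[4r,12r]$ with $d/\ell\in\mathbb Z+\frac12$. In both cases each nonzero $\mathbf n\in\ell\mathbb Z^3$ satisfies $|\mathbf n|\ge2r$ and $|\mathbf n\pm de_1|\ge2r$. So the translates of $\R_{12}(r)$ by distinct points of a coset $\Lambda$ of $\ell\mathbb Z^3$ commute.

Put $u(x)=\omega_\psi(A(x))$. Fix one of the vectors $e$, let $T=H\mp P_j\ge0$ generate the translations along $e$, and let a dot denote $\partial_e$. For a finitely supported real function $f$ on $\Lambda$, put $B=\sum f(\mathbf n)A(\mathbf n)$. Then $\|[B,\dot B]\|\le\chi\sum f^2$, and so
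\begin{align*}
0\le\langle e^{iB}\psi,Te^{iB}\psi\rangle&=\omega_\psi(T)+\int_0^1\omega_\psi(e^{-ivB}\dot Be^{ivB})\,dv\\
&\le\omega_\psi(T)+\sum f\,\partial_eu+\frac\chi2\sum f^2 .
\end{align*}
Taking $f=-\partial_eu/\chi$ on finite sets gives $\sum_\Lambda(\partial_eu)^2\le2\chi\,\omega_\psi(T)$. Adding the inequalities for the two signs, we obtain $\sum_\Lambda(\partial_ju)^2\le2\chi\,\omega_\psi(H)$ for $j=1,2,3$ and every coset $\Lambda$. Integration along the edges of the lattice now yields
\[
\sum_{j=1}^3\ \sum_{\mathbf n\in\ell\mathbb Z^3}\bigl(u(\mathbf n+\ell e_j)-u(\mathbf n)\bigr)^2\le6\ell^2\chi\,\omega_\psi(H).
\]
A real function $f$ on $\mathbb Z^3$ that vanishes at infinity satisfies $f(0)^2\le C\sum_{j,\mathbf n}(f(\mathbf n+e_j)-f(\mathbf n))^2$. For finitely supported $f$ this is the Cauchy--Schwarz inequality in Fourier space, since $(\sum_j(1-\cos q_j))^{-1}$ is integrable on the three-torus. The general case follows by passing to $(|f|-\varepsilon)_+$. By~\eqref{weak} we may apply this to $u-\omega(A)$.
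\end{proof}

Our basic tool has the form of the semiboundedness estimates that are equivalent to logarithmic Sobolev inequalities for free fields~\cite{federbush,gross}. It is also related to the Bekenstein-type bounds of Longo~\cite{longo} and of Hollands and Longo~\cite{hl}, and the first of these papers likewise uses tensor powers. Those bounds concern localized or approximately localized states, so we prove the version we need. The constant does not depend on $d$.

\begin{prop}\label{energy}
There is $C_0\ge1$ such that, for all self-adjoint $B\in\R_{12}(r)$ and all unit vectors $\psi\in\dom H$,
\[
\omega_\psi(B)\le\log\omega(e^B)+C_0\,r\,\omega_\psi(H).
\]
\end{prop}

\begin{proof}
We may suppose that $b\equiv\omega_\psi(B)-\log\omega(e^B)$ is positive. The $N$-fold tensor power of the net is again a vacuum net. In it, put $\Psi=\psi^{\otimes N}$, and let $\omega_N$ be the vacuum state. Let $Q$ be the spectral projection of the sum of the $N$ copies of $B$ for the interval $[N(\omega_\psi(B)-b/2),\infty)$. Markov's inequality gives $\omega_N(Q)\le e^{-L}$, where $L=Nb/2$. For $x$ in a neighborhood of $0$ that does not depend on $N$, we have $\omega_\psi(B(x))\ge\omega_\psi(B)-b/4$. By Chebyshev's inequality, $\omega_\Psi(I-Q(x))\to0$ uniformly for such $x$ as $N\to\infty$.

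For large $N$, apply the $(L,r)$-smoothing to $Q$ along each of $e_0,\dots,e_3$. These four operations commute, and the result $G$ is given by
\[
I-G=(1-\eta)^4\int(I-Q(x))\,h(x^0)\cdots h(x^3)\,d^4x .
\]
So $G$ satisfies~\eqref{lip} along each axis, and satisfies it with $2\kappa$ along $e_0\pm e_j$. By Lemma~\ref{log}(i), Lemma~\ref{grad} applies to $A=\log G$, with radius $5r$ and $\chi=12C_1L/r$.

Jensen's inequality gives $\omega_N(A)\le\log\omega_N(G)\le\log5-L$. On the other hand, $h$ concentrates at $0$ as $L\to\infty$, so $\omega_\Psi(I-G)\to0$. Since $\eta I\le G\le I$ and the logarithm is concave, $A\ge-L(I-G)/(1-\eta)$, and hence $\omega_\Psi(A)\ge-o(L)$. Lemma~\ref{grad} therefore gives
\[
(L-o(L))^2\le CrLN\,\omega_\psi(H).
\]
Divide by $LN$ and let $N\to\infty$.
\end{proof}

Hoeffding's lemma gives $\log\omega(e^{tB})\le t\,\omega(B)+t^2\|B\|^2/2$. Applying the proposition to $\pm tB$ and optimizing over $t$, we find
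\begin{equation}\label{pinsker}
|\omega_\psi(B)-\omega(B)|\le\|B\|\bigl(2C_0\,r\,\omega_\psi(H)\bigr)^{1/2}.
\end{equation}
We also need a standard consequence of positive energy.

\begin{lemma}\label{holo}
Let $A,B$ be bounded, with $[A(t),B]=0$ for $|t|\le\rho$, and let $\psi\in\Hi_\En$ be a unit vector. Then $\omega_\psi(A(t)B(t'))$ extends holomorphically to $\{(t,t')\in\mathbb C^2:|t-t'|<\rho\}$, with modulus at most $\|A\|\|B\|e^{\En(|t|+|t'|)}$.
\end{lemma}

\begin{proof}
Put $z=t-t'$. Use $\omega_\psi(e^{itH}Ae^{-izH}Be^{-it'H})$ for $\operatorname{Im}z\le0$, and $\omega_\psi(e^{it'H}Be^{izH}Ae^{-itH})$ for $\operatorname{Im}z\ge0$. Both expressions obey the bound and are entire in $t'$ for fixed $z$. They agree for real $z$ with $|z|\le\rho$, so Morera's theorem applies.
\end{proof}

\begin{lemma}\label{cluster}
Let $E\in\R_1(1)$ and $F\in\R_2(1)$ be effects, let $\psi\in\Hi_\En$ be a unit vector, and suppose $\epsilon\equiv\max(\En,1/d)\le1/16$. Then
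\[
|\omega_\psi(EF)-\omega_\psi(E)\omega_\psi(F)|\le C\sqrt\epsilon .
\]
\end{lemma}

\begin{proof}
By~\eqref{pinsker} it suffices to treat $\psi=\Omega$. Put $E_c=E-\omega(E)I$ and $F_c=F-\omega(F)I$. For each $\lambda\ge0$, \eqref{pinsker} gives $\|\Pi_\lambda E_c\Pi_\lambda\|^2\le2C_0\lambda$, and so $\|\Pi_\lambda E_c\Omega\|^2\le2C_0\lambda$. Hence $\|e^{-yH/2}E_c\Omega\|^2\le2C_0/y$ for $y>0$, and likewise for $F_c$. The function $f(z)=\omega(E_c(z)F_c)$ therefore satisfies $|f(-iy)|\le2C_0/y$. By Lemma~\ref{holo} and Cauchy's estimate, $|f(0)-f(-iy)|\le Cy/d$ for $y\le d/4$. Take $y=\sqrt d$.
\end{proof}

\section{Rare events in states of low energy}

We now prove inequalities (a) and (b) of Proposition~\ref{classical}. For the upper bounds, the idea is that weighting a vector by a small power of a smoothed effect costs little energy, whereas by Proposition~\ref{energy} a vector of little energy cannot favor an event that is rare in the vacuum. Put
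\[
\mu=(16C_0C_1)^{-1/2}\le\tfrac14,\qquad c_1=\mu/2 .
\]

\begin{lemma}\label{tilt}
Let $Q\in\R_{12}(r)$ be an effect with $\omega(Q)\le e^{-L}$, where $L\ge1$. Let $G$ be its $(L,r)$-smoothing, and $\kappa=C_1L/r$. Suppose that $\xi\in\dom H$, and that $\phi=G^{\mu/2}\xi$ satisfies $\langle\phi,H\phi\rangle\le(\lambda+4\mu^2\kappa)\|\phi\|^2$ with $\lambda\ge0$. Then
\[
\|\phi\|^2\le2e^{-c_1L+C_0r\lambda}\|\xi\|^2 .
\]
\end{lemma}

\begin{proof}
We may take $\|\phi\|=1$. Jensen's inequality gives $\|\xi\|^2=\omega_\phi(G^{-\mu})\ge e^{-\mu\,\omega_\phi(\log G)}$. Since $G\in\R_{12}(2r)$ and $\omega(G)\le2e^{-L}$, Proposition~\ref{energy} gives
\[
\omega_\phi(\log G)\le\log2-L+2C_0r\lambda+8C_0C_1\mu^2L=\log2-L/2+2C_0r\lambda.\qedhere
\]
\end{proof}

\begin{prop}\label{upper}
\begin{enumerate}
\item[(i)] If $Q\in\R_{12}(r)$ is an effect and $\psi\in\Hi_{1/r}$ is a unit vector, then $\omega_\psi(Q)\le C\,\omega(Q)^{c_1}$.
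\item[(ii)] For $0<\delta\le\frac12$ there are constants $\rho_\delta\ge1$ and $C_\delta$, depending only on $\delta$, with the following property. Let $E\in\R_2(\rho_\delta)'$ and $F\in\R_2(1)$ be effects with $\omega(E)\le e^{-L}$ and $\omega(F)\le e^{-L'}$, where $1\le L'\le L$. Then
\[
\omega(EF)\le C_\delta\,e^{-(1-\delta)L-c_1L'}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(i) It suffices to show that $q^2\le Ce^{-c_1L}$ whenever $L\ge1$ and $\omega(Q)\le e^{-L}$, where $q=\|Q^{1/2}\Pi_{1/r}\|$. Let $G$ be the $(L,r)$-smoothing of $Q$. Put $K=G^{\mu/2}$ and $m=\|K\Pi_{1/r}\|$.

Choose a unit vector $\xi_0\in\Hi_{1/r}$ with $\|Q^{1/2}\xi_0\|\ge3q/4$. Then $\|Q^{1/2}e^{-itH}\xi_0\|\ge q/2$ for $|t|\le r/4$. The function $h$ has mass at least $1/4$ on this interval, and $K^2\ge G\ge Q_h$. Hence $m^2\ge q^2/16$.

Next choose a unit vector $\xi\in\Hi_{1/r}$ with $\|K\xi\|\ge m/2$. Then $\|KH\xi\|\le m/r\le(2/r)\|K\xi\|$. By~\eqref{ims} and Lemma~\ref{log}(ii), Lemma~\ref{tilt} applies with $\lambda=2/r$. It gives $m^2\le Ce^{-c_1L}$.

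(ii) Put $\theta=\delta/4$, $\rho_\delta=2C_0C_1\theta^{-3}$ and $\tau=\rho_\delta/2$. Let $G_1$ be the $(L,\tau)$-smoothing of $E$ and $G_2$ the $(L',1)$-smoothing of $F$, with kernels $h_1$ and $h_2$. Then $G_2,\dot G_2\in\R_2(2)$ and $G_1,\dot G_1\in\R_2(2)'$. Put
\[
\xi=G_1^{(1-\theta)/2}\Omega,\qquad\phi=G_2^{\mu/2}\xi .
\]
Jensen's inequality gives $\|\xi\|^2\le2e^{-(1-\theta)L}$. Apply~\eqref{ims} to the product of the two powers, using $H\Omega=0$ and Lemma~\ref{log}(ii). This shows that Lemma~\ref{tilt} applies with $\lambda=C_1L/(\tau\theta^2)=\theta L/C_0$. Writing $f(t)=\omega(E(t)F)$, we obtain
\begin{equation}\label{avg}
\iint h_1(t)h_2(t')f(t-t')\,dt\,dt'\le\omega(G_1G_2)\le\|\phi\|^2\le4e^{-(1-2\theta)L-c_1L'}.
\end{equation}

It remains to pass from this average to $f(0)$. The function $f$ is nonnegative for real $|t|\le\rho_\delta-1$. By Lemma~\ref{holo} it is holomorphic and bounded by $1$ in the disk of radius $\rho_\delta-1$. Put $t_0=\sqrt\theta\,\tau/4\ge1$. For $|t|\le2t_0$ we have $h_1(t)\ge e^{-\theta L}/(4\tau)$. So by~\eqref{avg} the mean value $\bar f$ of $f$ over $[-t_0,t_0]$ satisfies
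\[
\bar f\le32\,\theta^{-1/2}e^{-(1-3\theta)L-c_1L'}.
\]
Let $J=\lceil4L\rceil$. On $[-t_0,t_0]$, $f$ differs by at most $2^{1-J}$ from its Taylor polynomial of degree $J-1$. Expansion in Legendre polynomials shows that the modulus of such a polynomial at $0$ is at most $J^2$ times its mean modulus on the interval. Thus $f(0)\le J^2(\bar f+2^{1-J})$. Since $J^2\le C_\delta e^{\theta L}$ and $2^{-J}\le e^{-2L}$, the claim follows.
\end{proof}

For the rest of this section, $E\in\R_1(1)$ and $F\in\R_2(1)$ are effects, $\psi\in\Hi_\En$ is a unit vector, and $\epsilon=\max(\En,1/d)$.

The lower bound is a quantitative form of the theorems of Borchers and Schlieder~\cite{borchers,schlieder} and of Reeh and Schlieder~\cite{rs}, which together imply that $\omega_\psi(EF)$ cannot vanish. We build local operators of controlled energy transfer that make $E$ and $F$ occur together. We then show that this would be impossible if $\omega_\psi(EF)$ were too small. The normalization by resolvents in the first step is like that of the measurement in~\cite{bt}.

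\begin{prop}\label{lower}
There are absolute constants $\epsilon_0>0$ and $\nu_0\ge1$ such that, if $\epsilon\le\epsilon_0$,
\[
\omega_\psi(EF)\ge C^{-1}\bigl(\omega(E)\,\omega(F)\bigr)^{\nu_0}.
\]
\end{prop}

\begin{proof}
We may assume $\omega(E)\omega(F)>0$. Put $C_2=8C_0C_1$ and
\[
L=1-64C_2\log\bigl(\omega(E)\omega(F)\bigr).
\]
All smoothings in this proof have parameters $(L,1)$, so $\kappa=C_1L$.

\emph{Step 1: normalizing the effects.} Let $G$ be the smoothing of $E$, and put $A=\log G$ and $f(\lambda)=\log\omega(G^\lambda)$. We use Herbst's argument~\cite{ledoux}. For $0<\lambda\le\frac12$, by~\eqref{ims} and Lemma~\ref{log}(ii), the normalization of $G^{\lambda/2}\Omega$ has mean energy at most $4\lambda^2\kappa$. Applying Proposition~\ref{energy} to this vector and to $\lambda A\in\R_1(2)$ gives $\lambda f'(\lambda)-f(\lambda)\le C_2\lambda^2L$. Integrating,
\[
f(\lambda)/\lambda\le\omega(A)+C_2\lambda L .
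\]
Also $f(\lambda)\ge\log\omega(E)\ge-L/(64C_2)$. Taking $\lambda=1/(8C_2)$, we get $\omega(A)\ge-L/4$.

With $X_u=(G+u)^{-1}$, define positive operators in $\R_1(2)$ by
\[
M_1(t)=h(t)\int_0^\infty X_uE(t)X_u\,du .
\]
Their integral is $\bar M_1=(I-\eta G^{-1})/(1-\eta)$. Since $-L\le A\le0$, concavity gives $I+A/L\le\bar M_1\le I$. Hence $\omega(\bar M_1)\ge3/4$. Define $Y_w$, $M_2(t)$ and $\bar M_2$ from $F$ in the same way. As $\bar M_1\bar M_2\ge\bar M_1+\bar M_2-I$, \eqref{pinsker} gives
\begin{equation}\label{half}
\omega_\psi(\bar M_1\bar M_2)\ge\tfrac12-C\sqrt\epsilon .
\end{equation}

\emph{Step 2: undoing the time shifts.} Write $\alpha_t$ for time translation. Let $N_i(t)\in\R_i(2)$, for $|t|\le1$, be bounded, weakly continuous families of positive operators with integrals $\bar N_i$. We claim that, for small $\epsilon$,
\begin{equation}\label{shift}
\Bigl|\iint\omega_\psi\bigl(\alpha_{-t}(N_1(t))\,\alpha_{-t'}(N_2(t'))\bigr)\,dt\,dt'-\omega_\psi(\bar N_1\bar N_2)\Bigr|\le C\epsilon\,\|\bar N_1\|\|\bar N_2\|.
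\end{equation}
Indeed, for $B_i\in\R_i(2)$, Lemma~\ref{holo} and Cauchy's estimate on the polydisk of radius $1/(4\epsilon)$ give
\[
\omega_\psi(B_1(t)B_2(t'))=\sum_{i,j\ge0}c_{ij}(B_1,B_2)\,t^it'^j,\qquad|c_{ij}(B_1,B_2)|\le2(4\epsilon)^{i+j}\|B_1\|\|B_2\|.
\]
The $c_{ij}$ are bilinear and commute with weak integrals, being Cauchy integrals of the expressions in the proof of that lemma. So the double integral in~\eqref{shift} equals $\sum(-1)^{i+j}c_{ij}(\int t^iN_1,\int t^jN_2)$. By positivity, $\|\int t^iN_1(t)\,dt\|\le\|\bar N_1\|$, and likewise for $N_2$. The term $i=j=0$ is $\omega_\psi(\bar N_1\bar N_2)$, and~\eqref{shift} follows.

Put $Q=EF$. Note that $\alpha_{-t}(X_uE(t)X_u)=X_u(-t)EX_u(-t)$. Thus, if $\epsilon_0$ is small enough, \eqref{half} and~\eqref{shift} give
\begin{equation}\label{mass}
\frac25\le\int h(t)h(t')\,\|Q^{1/2}X_u(-t)Y_w(-t')\psi\|^2\,dt\,dt'\,du\,dw\le2 .
\end{equation}
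If $X_u$ is replaced by $\dot X_u$, or $Y_w$ by $\dot Y_w$, the integral is at most $2\kappa^2$. This follows from~\eqref{shift} and Lemma~\ref{log}(iii), since $E_h\le G$, and likewise for $F$.

\emph{Step 3: bounding the frequencies.} Substitute $t=v+y$ and $t'=v-y$. For $z=(y,u,w)\in[-1,1]\times(0,\infty)^2$ put
\[
Z_z=X_u(-y)Y_w(y)\in\R_{12}(3),\qquad d\Sigma(z)=2g_0^2e^{-8Ly^2}\,dy\,du\,dw,
\]
\[
W_z(v)=e^{-4Lv^2}Q^{1/2}Z_z(-v)\psi .
\]
The squared norm of $W$ in $L^2(dv\,d\Sigma;\Hi)$ is the integral in~\eqref{mass}, with $h(t)h(t')$ replaced by the larger weight $g(t)g(t')1_{|y|\le1}$. Hence $\|W\|^2\ge2/5$. The difference of the two weights, multiplied by $1+v^2$, has integral at most $C\sqrt Le^{-4L}$. Moreover
\[
\iint\|X_u\|^2\|Y_w\|^2\,du\,dw\le e^{2L},
\]
and by Lemma~\ref{log}(iii) a dot on either factor costs at most $\kappa^2$. Combining this with the upper bounds in Step~2, we get $\|\partial_vW\|\le C_3L$. Let $\widehat W_z(\lambda)=\int e^{i\lambda v}W_z(v)\,dv$. Plancherel's theorem gives
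\begin{equation}\label{low}
\frac1{2\pi}\int_{|\lambda|\le3C_3L}\int\|\widehat W_z(\lambda)\|^2\,d\Sigma(z)\,d\lambda\ge\frac25-\frac19>\frac14 .
\end{equation}

\emph{Step 4: analytic continuation.} Let $Z\in\R_{12}(3)$. The vector $Z(\zeta)\psi=e^{i\zeta H}Ze^{-i\zeta H}\psi$ is holomorphic for $\operatorname{Im}\zeta>0$, with norm at most $e^{\operatorname{Im}\zeta}\|Z\|$. We claim that for each $S\ge1$ there is $\vartheta>0$, depending only on $S$, such that
\begin{equation}\label{rs}
\|Q^{1/2}Z(v+i)\psi\|\le e^2\|Z\|\,\omega_\psi(Q)^\vartheta\qquad(|v|\le S).
\end{equation}
To see this, put $T_\pm=(H\pm P_2)/2$, so that $0\le T_\pm\le H$, and consider
\[
\Phi(\zeta_+,\zeta_-)=e^{i(\zeta_++\zeta_-)}\,Q^{1/2}e^{i(\zeta_+T_++\zeta_-T_-)}Ze^{-i(\zeta_+T_++\zeta_-T_-)}\psi .
\]
Since $\psi\in\Hi_1$, this function is continuous and bounded by $\|Z\|$ on the product of the closed upper half planes, and it is holomorphic in each variable. For real $\zeta_+\ge4$ and $\zeta_-\le-4$, the operator $Z$ is translated by a vector in the span of $e_0,e_2$ with $|x^2|\ge|x^0|+4$. The translate commutes with $Q$, so there $\|\Phi\|\le\|Z\|\omega_\psi(Q)^{1/2}$. Apply the two-constants theorem in each variable in turn, and set $\zeta_\pm=v+i$. This gives~\eqref{rs}, with $\vartheta$ equal to half the minimum, over $|v|\le S$, of the product of the harmonic measures of $[4,\infty)$ and $(-\infty,-4]$ at $v+i$.

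Now $\widehat W_z(\lambda)=\int e^{-i\lambda v-4Lv^2}Q^{1/2}Z_z(v)\psi\,dv$. Move the contour to $\operatorname{Im}v=1$ and use~\eqref{rs}. For $|\lambda|\le3C_3L$ we obtain
\[
\|\widehat W_z(\lambda)\|\le Ce^{(3C_3+4)L}\|Z_z\|\bigl(\omega_\psi(Q)^\vartheta+e^{-4LS^2}\bigr).
\]
Since $\int\|Z_z\|^2d\Sigma\le CLe^{2L}$, \eqref{low} implies
\[
1\le e^{C_4L}\bigl(\omega_\psi(Q)^\vartheta+e^{-4LS^2}\bigr),
\]
with $C_4\ge3$ independent of $S$. Choose $4S^2=C_4+1$. Then $\omega_\psi(Q)^\vartheta\ge e^{-C_4L}/2$, and the definition of $L$ gives the result.
\end{proof}

Finally, we carry Proposition~\ref{upper}(ii) over from the vacuum to $\psi$. We approximate a functional by one that is dominated by a multiple of $\omega$, as in the smoothing lemma of Datta and Renner~\cite{dr}. Put $c_2=c_1/\nu_0$.

\begin{prop}\label{upperpsi}
For $0<\delta\le\frac12$ there are constants $\epsilon_\delta>0$ and $C'_\delta$, depending only on $\delta$, such that if $\epsilon\le\epsilon_\delta$,
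\[
\omega_\psi(EF)\le C'_\delta\,\omega_\psi(E)^{1-\delta}\,\omega_\psi(F)^{c_2}.
\]
The same holds with $E$ and $F$ exchanged.
\end{prop}

\begin{proof}
Since $1-\delta\ge c_2$, the stronger of the two inequalities is the one in which the less probable effect carries the exponent $1-\delta$. By symmetry we may therefore assume $0<q\equiv\omega_\psi(E)\le\omega_\psi(F)$. Put $\delta'=\delta/(1+2/c_1)$ and $\mathfrak N=\R_2(\rho_{\delta'})$, and take $\epsilon_\delta=\min(\epsilon_0,1/(\rho_{\delta'}+1))$. Then $E\in\mathfrak N'$.

By Proposition~\ref{upper}(i), $\omega_\psi(B)\le C_5\,\omega(B)^{c_1}$ for effects $B\in\mathfrak N$, and we may take $C_5\ge4e$. Put $\lambda=(C_5/q^2)^{1/c_1}$. Considering the cases $\omega(B)\ge1/\lambda$ and $\omega(B)<1/\lambda$, we see that $\omega_\psi(B)-\lambda\omega(B)\le q^2$. So the positive part $\Delta$ of $\omega_\psi-\lambda\omega$ on $\mathfrak N$ has norm at most $q^2$. On $\mathfrak N$ we have
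\[
\omega_\psi(E\,\cdot\,)\le\omega_\psi\le\lambda\omega+\Delta .
\]
Let $\pi$ and $\xi$ be the GNS representation and vector of $\Delta$. The right side is induced by the vector $\Xi=\sqrt\lambda\,\Omega\oplus\xi$ in the representation $\mathrm{id}\oplus\pi$. Hence there is an effect $T$ in the commutant of this representation with $\omega_\psi(EB)=\langle\Xi,T(B\oplus\pi(B))\Xi\rangle$ for $B\in\mathfrak N$. The compression $E'$ of $T$ to $\Hi$ is an effect in $\mathfrak N'$. For effects $B\in\mathfrak N$, the triangle inequality gives
\begin{equation}\label{tri}
\bigl|\omega_\psi(EB)^{1/2}-(\lambda\,\omega(E'B))^{1/2}\bigr|\le\|\xi\|\le q .
\end{equation}

Taking $B=I$ shows that $\omega(E')\le4q/\lambda\equiv e^{-L}$, where $L\ge1+\log(1/q)$. Proposition~\ref{lower}, applied to $I$ and $F$, gives $\omega(F)\le(C\omega_\psi(F))^{1/\nu_0}\equiv e^{-L'}$ with $C\ge1$, so that $L'\le L$. If $L'<1$, then $\omega_\psi(F)$ exceeds an absolute positive constant and the claim is trivial. Otherwise Proposition~\ref{upper}(ii) gives
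\[
\lambda\,\omega(E'F)\le C\,C_{\delta'}\lambda^{\delta'}q^{1-\delta'}\omega_\psi(F)^{c_2}\le C\,C_{\delta'}\,q^{1-\delta}\omega_\psi(F)^{c_2}.
\]
By~\eqref{tri}, $\omega_\psi(EF)\le2\lambda\,\omega(E'F)+2q^2$. Since $q^2\le q\,\omega_\psi(F)$, the proof is complete.
\end{proof}

\section{Applications to algebraic quantum field theory}

A measurement with $n$ outcomes in a von Neumann algebra is a family of $n$ effects in the algebra with sum $I$. A state $\rho$, together with $k$ such measurements in each of $\R_1(R)$ and $\R_2(R)$, defines a behavior $p(a,b)=\rho(E_aF_b)$. We say that $\rho$ is \emph{$(k,n)$-local} if all behaviors obtained in this way are local.

\begin{prop}\label{theorem}
There is an absolute constant $\Gamma$ such that the following statements hold for every vacuum net in $s\ge3$ space dimensions, all $R>0$, and all $k,n\ge2$.
\begin{enumerate}
\item[(i)] If $R\max(\En,1/d)\le(kn)^{-\Gamma}$, then every normal state supported in $\Hi_\En$ is $(k,n)$-local across $\R_1(R),\R_2(R)$.
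\item[(ii)] In particular, if $d\ge4^\Gamma R$, then $\beta=1$ for the vacuum, and for every normal state with energy spectrum in $[0,4^{-\Gamma}/R]$.
\item[(iii)] If $H\ge m>0$ on the orthogonal complement of $\Omega$, then the vacuum is $(k,n)$-local whenever $d\ge4^\Gamma R+\Gamma m^{-1}\log(kn)$.
\end{enumerate}
\end{prop}

\begin{proof}
All our constants are independent of the net, so we may choose the unit of length to make $R=1$. The local behaviors form a closed convex set, so it suffices to consider a unit vector $\psi\in\Hi_\En$. Put $\epsilon=\max(\En,1/d)$.

For $\epsilon\le\min(\epsilon_0,1)$, Propositions~\ref{upper}(i) and~\ref{lower} give
\[
\omega_\psi(EF)\ge C^{-1}\bigl(\omega_\psi(E)\,\omega_\psi(F)\bigr)^{\nu},\qquad\nu=\nu_0/c_1 .
\]
This is condition (b) of Proposition~\ref{classical}. Put $c=c_2$ and $\delta=c/(8\nu)$. For $\epsilon\le\epsilon_\delta$, Proposition~\ref{upperpsi} gives condition (a). All the constants involved are absolute, and hence so is the exponent $\gamma$ of Proposition~\ref{classical}. By Lemma~\ref{cluster}, condition (c) holds if $\epsilon\le1/16$ and $C\sqrt\epsilon\le(kn)^{-\gamma}$. Since $kn\ge4$, all these requirements follow from $\epsilon\le(kn)^{-\Gamma}$ for a suitable absolute $\Gamma\ge\gamma$. This proves (i).

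Statement (ii) is the case $k=n=2$, since a self-adjoint contraction $A$ corresponds to the measurement $\{(I\pm A)/2\}$.

For (iii), conditions (a) and (b) hold because $d\ge4^\Gamma$. Fredenhagen's cluster theorem~\cite{fredenhagen} states that, under the gap assumption, self-adjoint contractions with $[E(t),F]=0$ for $|t|\le\tau$ satisfy $|\omega(EF)-\omega(E)\omega(F)|\le e^{-m\tau}$. Taking $\tau=d-2$ gives (c).
\end{proof}

By isotony, it follows that for any two bounded regions $O_1,O_2$ the vacuum is not Bell correlated across $O_1$ and $O_2+\mathbf x$ once $|\mathbf x|$ is large enough. So the question of~\cite{hc} has a negative answer in every irreducible vacuum representation in physical spacetime. This includes the massive free scalar field of~\cite{oqp}. Given a mass gap, the size $kn$ of any Bell experiment in which the vacuum shows a violation must grow at least exponentially with the distance.

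Suppose that the net is also weakly additive, with nonabelian local algebras. Then every vector of bounded energy is entangled across the two regions~\cite{hc}. By Proposition~\ref{theorem}(ii), the nowhere dense set of vectors that are not Bell correlated contains the whole unit sphere of $\Hi_{4^{-\Gamma}/R}$ when $d\ge4^\Gamma R$. These states, the vacuum among them, are thus entangled and yet satisfy the CHSH inequality, as Werner's states do~\cite{werner}.

Both restrictions in~\eqref{main} have the right dependence on $R$. In a dilation covariant theory, such as the massless free field, the vacuum value of $\beta$ depends only on $d/R$, and for that field it is $\sqrt2$ when the double cones touch~\cite{sw88}. As for the energy, we have the following converse.

\begin{prop}\label{converse}
If the algebra of a double cone of radius $R$ is nonabelian, there is $\En<\infty$ such that, for all sufficiently large $d$, some unit vector in $\Hi_\En$ is Bell correlated across $\R_1(R),\R_2(R)$.
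\end{prop}

\begin{proof}
The algebra of the double cone centered at the origin contains a partial isometry $V\ne0$ with $V^2=0$. By irreducibility there is a local operator $T$ with $\|VT\Omega\|=1$. Put $T_0=V^*VT$ and $T_1=VT$, so that $\omega(T_i^*T_j)=\delta_{ij}$. Let
\[
\phi=2^{-1/2}\sum_{i=0,1}T_i(\mathbf a_1)T_i(\mathbf a_2)\Omega .
\]
For large $d$, this vector is maximally entangled for the two algebras of $2\times2$ matrices generated by $V(\mathbf a_1)$ and $V(\mathbf a_2)$. Its normalization therefore has $\beta=\sqrt2$. By~\eqref{weak}, as $d\to\infty$,
\[
\langle\phi,e^{itH}\phi\rangle\to\tfrac12\sum_{i,j}\omega(T_i^*T_j(t))^2 .
\]
The limit is continuous in $t$ and equals $1$ at $t=0$. By L\'evy's continuity theorem, the energy distributions of $\phi$ converge weakly to a probability measure. So there is $\En$ such that, for all large $d$, the normalizations of $\Pi_\En\phi$ and $\phi$ are within $1/10$ of each other. The former then has $\beta\ge\frac45\sqrt2>1$.
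\end{proof}

In a dilation covariant theory, $\En$ in Proposition~\ref{converse} can be taken proportional to $1/R$. Together with Proposition~\ref{theorem}, this shows that the least energy cutoff permitting Bell correlation between distant regions of radius $R$ is then of order $1/R$.

We have not tried to make $\Gamma$ small. Our results do not cover one or two space dimensions, where the lattice inequality in Lemma~\ref{grad} fails, nor unbounded regions such as wedges. Also, the required distance grows with $k$ and $n$, so we make no claim that a single local model describes all measurements in two fixed regions.

\end{document}
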